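\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\kk}{\mathbf k}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

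\title[Slope gaps on an arbitrary translation surface]
{The gap distribution of slopes on an arbitrary translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every translation surface, the gaps between slopes of saddle connections
have a limiting distribution along a set of lengths of logarithmic density
one. We prove that its density is continuous and has finitely many
real-analytic pieces, with break points in the field of definition of the
orbit closure. The density is a polynomial near $0$, it vanishes at $0$ only
for lattice surfaces, and it is asymptotic to $ct^{-r-2}$, where $r$ is the
rank of the orbit closure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Saddle connections and slopes}

Let $\om$ be a \emph{translation surface} of area one and genus $g\ge2$, that
is, a holomorphic one-form on a compact Riemann surface $X$. Its zero set
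$\Sigma$ is the set of singular points of the flat metric $|\om|$. A
\emph{saddle connection} is a straight segment that meets $\Sigma$ exactly at
its endpoints. We write $\La_\om\subset\C=\R^2$ for the set of holonomy
vectors $\int_\gamma\om$ of oriented saddle connections $\gamma$.

Let $s_R^{(0)}<\dots<s_R^{(N(R)-1)}$ be the distinct slopes of the vectors
$(x,y)\in\La_\om$ with $0\le y\le x\le R$. The scaled \emph{gaps}, counted with
multiplicity, form the list
$$
\G_R=\Bigl\{R^2\bigl(s_R^{(i+1)}-s_R^{(i)}\bigr):0\le i<N(R)-1\Bigr\}.
$$
Athreya, Chaika and Leli\`evre~\cite{ACL} proved that on the golden L these
gaps have a limiting density, which is continuous and has finitely many
real-analytic pieces. We show that this structure is present on all
translation surfaces, and we determine the behavior of the density at $0$ and
at $\infty$.

\subsection{Orbit closures}

Let $\M$ be the closure of the $\GL^+(2,\R)$-orbit of $\om$ in its stratum. By
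Eskin--Mirzakhani and Eskin--Mirzakhani--Mohammadi~\cite{EMi,EMM}, $\M$ is
linear in period coordinates, and its area-one locus $\M_1$ carries a natural
$\SL(2,\R)$-invariant probability measure $\mu$. We use three invariants of
$\M$, recalled in \S\ref{sec:strata}: its complex dimension $d$, its rank $r$,
and its field of definition $\kk$. For the golden L they are $2$, $1$ and
$\Q(\sqrt5)$. For a component of a stratum they are $2g+|\Sigma|-1$, $g$ and
$\Q$.

\subsection{Gap distributions}

Let $S\subset\R$ be a finite set containing $0$, and let $I$ be a component of
$\R\setminus S$. Denote by $\F_S(I)$ the smallest real vector space of
functions on $I$ that contains $1$ and is closed under taking primitives and
under multiplication by $|t-s|^{\pm1/2}$ for $s\in S$. These iterated
integrals are real-analytic on $I$. Examples are $t^{-2}\ln t$ and
$t^{-2}\operatorname{artanh}\sqrt{1-4/t}$, both of which occur for the golden
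L.

\begin{Theorem}\label{theorem:main}
Let $\om$ be any translation surface of area one and genus at least two. There
are a probability density $f:[0,\infty)\to[0,\infty)$, depending only on $\M$,
and a set $Z\subset[1,\infty)$ of logarithmic density zero, such that for
$0\le a<b\le\infty$,
\begin{equation}\label{eq:limit}
\lim_{R\to\infty,\ R\notin Z}\frac{|\G_R\cap(a,b)|}{N(R)}=\int_a^bf(t)\,dt.
\end{equation}
For $\mu$-almost every surface in $\M_1$ one can take $Z=\emptyset$. The
density has the following properties.
\begin{enumerate}
\item[(i)] It is continuous on $[0,\infty)$. There is a finite set
$S\subset\kk$ such that $f|_I\in\F_S(I)$ for each component $I$ of
$(0,\infty)\setminus S$. In particular $f$ has finitely many real-analytic
pieces.
\item[(ii)] On some interval $[0,t_0]$, $t_0>0$, it is a polynomial of degree
at most $d-3$. This polynomial is zero if $\om$ is a lattice surface.
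Otherwise $f(0)>0$.
\item[(iii)] As $t\to\infty$, $t^{r+2}f(t)$ tends to a finite positive limit.
\end{enumerate}
\end{Theorem}

\begin{Remark}
By (ii) and (iii), $f$ is never real-analytic on all of $(0,\infty)$. This
answers the first question of \cite[\S5]{ACL}: the distribution of a generic
surface is not real-analytic, but it is so away from finitely many rational
points. The third question there asks for a surface that has small gaps but
whose gap distribution has no support at $0$. By (ii) there is none, since
lattice surfaces have no small gaps~\cite{AC}.
\end{Remark}

\begin{Remark}
By (iii), $\int_t^\infty f$ is asymptotic to a multiple of $t^{-r-1}$. So the
gaps determine the rank, and the tail is quadratic exactly in rank one. For a
generic surface of genus $g$ its order is $t^{-g-1}$. The quadratic tail
attributed to such surfaces in \cite[\S1.6]{ACL} is therefore valid only as an
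upper bound.
\end{Remark}

\begin{Remark}
We do not prove that $Z$ can be taken empty for every surface; see
\S\ref{subsec:Z}. Properties (i)--(iii) do not depend on this point.
\end{Remark}

\subsection{Lattice surfaces and typical surfaces}

After~\cite{ACL}, Uyanik--Work~\cite{UW} proved piecewise analyticity for all
lattice surfaces. Kumanduri--Sanchez--Wang~\cite{KSW} showed that in this case
there are finitely many pieces and the tail is comparable to $t^{-2}$, and
Osman--Southerland--Wang~\cite{OSW} obtained a rate of convergence. Beyond
lattice surfaces, Sanchez~\cite{Sanchez} computed the distribution for doubled
slit tori. According to~\cite{FS}, piecewise analyticity for $\mathcal H(2)$
follows from the transversal of Work~\cite{Work}.

Athreya--Chaika~\cite{AC} proved that gaps between directions have a limiting
distribution on almost every surface of a stratum. The most general regularity
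results that we know are those of Fu--Sanchez~\cite{FS}. For strata, and for
other orbit closures under an equidistribution hypothesis, they show that the
distribution function is absolutely continuous, and Lipschitz away from $0$.
They ask whether their Lipschitz bound for joint gap distributions extends to
the boundary of $[0,\infty)^m$. It does, because each marginal has density
$f$, and $f$ is bounded by Theorem~\ref{theorem:main}.

The main content of our theorem is (i)--(iii). The limit \eqref{eq:limit}
follows by familiar arguments from equidistribution theorems
of~\cite{EMM,Forni,AG}.

\subsection{Strategy of proof}

As in \cite{ElM,MS,AC}, we study the probability that $\La_\om$ misses a
triangle with a vertex at the origin. We use this triangle in place of the disk
to define Delaunay triangulations. In the plane this idea is due to
Chew~\cite{Chew}. On translation surfaces Gu\'eritaud~\cite{Gu} used squares in
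the same way, and Zykoski~\cite{Zy} studied the resulting polyhedral cells of
strata. The main step, in \S\ref{sec:cells}, is that every orbit closure is cut
into \emph{finitely many} polyhedral cells. Our probability is then computed
from volumes of polyhedra cut by a quadric, which are treated in
Appendix~\ref{appendix:volume}. We prove (i)--(iii) in \S\ref{sec:density} and
the limit in \S\ref{sec:equi}.

\section{Strata, orbit closures, and cylinders}\label{sec:strata}

\subsection{Branches and measures}

The class $[\om]=x+iy\in H^1(X,\Sigma;\C)$ gives local coordinates on the
stratum. In these coordinates the area $A$ is a rational bilinear form in
$(x,y)$, and $\M$ is locally a finite union of $d$-dimensional subspaces
$L=L_\R\otimes\C$, which we call \emph{branches}~\cite{EMi,EMM}. There is a
measure $\nu$ on $\M$ that is a constant multiple of Lebesgue measure on each
branch. Under the scaling identification $\M=\M_1\times(0,\infty)$,
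\begin{equation}\label{eq:cone}
\nu=\mu\otimes\mathrm d(A^d).
\end{equation}
The branches are defined over a real number field, and the smallest such field
is $\kk$~\cite{Wfield}. The image of a branch in $H^1(X;\C)$ is
symplectic~\cite{AEM}, and its dimension is $2r$. By a theorem of Smillie
(see~\cite{SW}), $d=2$ exactly for lattice surfaces. By Filip~\cite{Filip},
$\M$ is an algebraic subvariety of the stratum.

We use the following consequence of analytic continuation without further
comment. If a path in the stratum starts in $\M$ and its periods stay in a
branch $L$, then the path stays in $\M$, and $L$ remains a branch along it,
with the same multiple of Lebesgue measure.

A saddle connection defines a linear form on $L$. The words \emph{independent}
and \emph{span} refer to these forms. Call $\om\in\M$ \emph{generic} if it lies
on only one branch, has no saddle connection of slope $0$, $1$ or $\infty$, and
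has no two independent parallel saddle connections. Almost every point of each
branch is generic.

\subsection{Cylinders and short saddle connections}

For a cylinder $C$, let $h(C)$ be its height, $w(C)$ its circumference, and
$\gamma_C^*\in H^1(X,\Sigma;\Z)$ the intersection number with its core curve.
Parallel cylinders are oriented coherently. We need four known results.

\begin{enumerate}
\item[(C1)] \cite[Theorem 1.1]{Wcyl}. Shearing all the cylinders in one
direction by the same amount keeps a surface in $\M$. So on a generic surface
the sum $\sum h(C)\gamma_C^*$ over these cylinders lies in $L_\R$.
\item[(C2)] \cite[Theorem 1.4]{MW}. There is a constant $B=B(\M)$ such that
$w(C)\le Bw(C')$ for any two parallel cylinders on a generic surface.
\item[(C3)] \cite[\S8]{Wcyl}. There are a horizontally periodic surface in $\M$
and a branch through it on which the horizontal saddle connections span a space
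of dimension exactly $r$. (Take a surface whose twist space equals its cylinder
preserving space.)
\item[(C4)] \cite{Dozier}. The surfaces in $\M_1$ having $j$ independent saddle
connections of length at most $\eps$ form a set of measure $O(\eps^{2j})$.
\end{enumerate}

\section{Triangulations and polyhedral cells}\label{sec:cells}

\subsection{Empty frames}

Put $\ell_1=x$, $\ell_2=-y$ and $\ell_3=y-x$ on $\R^2$, and let
$\|v\|=\max_i|\ell_i(v)|$. A \emph{frame} is a triangle
$D=\{\ell_i\le a_i,\ i=1,2,3\}$ with $a_1+a_2+a_3>0$. Its $i$th side lies on
the line $\ell_i=a_i$. An \emph{empty} triangle is a plane triangle with a
continuous map to $X$ that restricts to a local translation from its interior
to $X\setminus\Sigma$. The map need not be injective. On a generic surface,
each closed side of an empty frame contains at most one singular point.

A saddle connection $e$ on a generic surface has one orientation for which
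exactly one of the numbers $\ell_i(e)$ is positive. We call this $i$ its
\emph{type}. The smallest frame $D(e)$ containing $e$ has the tail of $e$ as a
vertex and the head of $e$ in the interior of the opposite side, which is the
$i$th. Call $e$ a \emph{Delaunay edge} if $D(e)$ is empty.

Take a sector of directions of type $i$ at a singular point, and grow a frame
in it from that vertex until the opposite side meets $\Sigma$. This must
happen, as the inradius of an empty triangle is at most
$\max\dist(\cdot,\Sigma)$. Hence each such sector contains exactly one Delaunay
edge, and this edge minimizes $\ell_i$ among the saddle connections of the
sector. In particular,
\begin{equation}\label{eq:rho}
\rho(\om):=\min\{x:(x,y)\in\La_\om,\ 0<y<x\}
=\min\{x(e):e\text{ a Delaunay edge of type }1\}.
\end{equation}

\begin{lemma}\label{lemma:triang}
The Delaunay edges of a generic surface triangulate it. Every saddle connection
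$\gamma$ is homologous to a signed sum of Delaunay edges $e$ with
$\|e\|\le\|\gamma\|$.
\end{lemma}

\begin{proof}
Suppose that Delaunay edges $e,e'$, possibly equal, cross transversally.
Develop their frames $D,D'$ from the crossing point. The two maps to $X$ agree
on $D\cap D'$, so neither endpoint of $e'$ lies in $\inte D$. The crossing
point does, so the two endpoints satisfy $\ell_i\ge a_i$ for different indices
$i$. Thus $a_i'\ge a_i$ for two indices. By symmetry $a_i\ge a'_i$ for two
indices, and so $a_i=a_i'$ for some $i$. The $i$th sides then overlap, and each
contains an endpoint of its own edge. By genericity these endpoints coincide.
So $e$ and $e'$ develop into the same line, a contradiction.

Let $pq$ be a Delaunay edge, say of type $1$ with tail $p$. Push the third side
of its frame outward until it meets a singular point $o$. The first two sides
already contain $q$ and $p$, so $o$ is interior to the third:
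\begin{equation}\label{eq:signs}
\ell_1(o)<\ell_1(q),\qquad\ell_2(o)<\ell_2(p),\qquad\ell_3(o)>\ell_3(p).
\end{equation}
The three sides of the triangle $pqo$ lie in this empty frame, so they are
Delaunay edges. No Delaunay edge enters the triangle, since it would cross a
side. Pushing the second side instead gives such a triangle on the other side
of $pq$. So all complementary regions are triangles.

For the last assertion we use induction on $\|\gamma\|$, which takes a discrete
set of values. If $\gamma=pq$ is not Delaunay, the Delaunay edge $po$ in its
sector has $o\in\inte D(\gamma)$. Pulling the path $opq$ tight gives a chain of
saddle connections from $o$ to $q$ that develops into the plane triangle $opq$.
Each link, like $po$, lies in $D(\gamma)$ and has an endpoint in
$\inte D(\gamma)$. So its norm is less than $\|\gamma\|$.
\end{proof}

\subsection{The cells}

Let $\tau$ be the combinatorial type of one of these triangulations, together
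with the types and orientations of its edges. A stratum has finitely many
$\tau$. Let $C_\tau$ be the set of complex $1$-cocycles $z$ on $\tau$ for which
every $\ell_i(z(e))$ has the prescribed sign. It is an open convex rational
polyhedral cone. For $z\in C_\tau$, the vertices of each face are interior to
the three sides of the smallest frame containing that face. So the faces are
nondegenerate, and they glue to a surface $\om_\tau(z)$.

We claim that the frames of the faces of $\om_\tau(z)$ are empty. Let two faces
with frames $D,D'$ share an edge $pq$, the first face being as in
\eqref{eq:signs}. The region $\ell_2\le\ell_2(p)$, $\ell_3\ge\ell_3(p)$ lies on
the same side of the line $pq$ as $o$. Hence every point of $\inte D$ strictly
beyond this line lies in $\inte D(pq)\subset\inte D'$. Now suppose that a
segment in $\inte D$ runs from the interior of the first face to a singular
point. Applying this observation at each edge crossed, we find that the
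singular point is interior to the frame of a face of which it is a vertex. This
is impossible, and the claim follows.

So whenever $\om_\tau(z)$ is generic, its Delaunay triangulation is $\tau$. The
set $\om_\tau^{-1}(\M)$ is a locally finite union of nonempty sets
$L\cap C_\tau$, with $L$ a branch. We call these sets the \emph{cells} of $\M$.
Up to a null set and the automorphisms of $\tau$ they partition $\M$. Thus
there are constants $c_{\tau,L}>0$ with
\begin{equation}\label{eq:cells}
\int_\M\psi\,d\nu=\sum_{\tau,L}c_{\tau,L}\int_{L\cap C_\tau}\psi(\om_\tau(z))\,dz
\qquad\text{for all Borel }\psi\ge0.
\end{equation}

\begin{Theorem}\label{theorem:finite}
Every orbit closure has finitely many cells.
\end{Theorem}

Algebraicity bounds the number of branches in a chart near the boundary of
moduli space; this argument is due to Dozier~\cite{Dozier}. It is not enough
here, because our edges cross long cylinders obliquely and so twist an
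unbounded number of times relative to such a chart. We remove the twisting with
(C1) and (C2).

\subsection{Large frames}

A fixed element of $\SL(2,\R)$ makes all frames equilateral. It preserves $\M$,
$\mu$ and the branches. We call the result of applying it the \emph{equilateral
model}, and we transport the notion of a generic surface accordingly.

\begin{lemma}\label{lemma:large}
Let $D$ be an empty equilateral triangle of inradius $R_D$. Suppose that its
center lies in a cylinder $C$ of circumference $w\le R_D/2$ that is not
parallel to a side. Then $h(C)\ge R_D-w$. Develop $C$ as an open strip through
the center, and call the side of $D$ that makes the largest angle with $C$ the
\emph{steep side}. Then the part of $D$ outside the strip consists of at most
two pieces of diameter less than $2w$, each containing an endpoint of the steep
side.
\end{lemma}

\begin{proof}
Each boundary line of the strip carries singular points at spacing at most $w$.
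This gives the bound on $h(C)$, and it shows that these lines cut $D$ in chords
of length at most $w$. The length of a chord parallel to $C$ is a concave
function of its level. It exceeds $w$ at the center, and it is largest at the
vertex opposite the steep side. So that vertex lies in the strip. Each piece
outside the strip is therefore a triangle, possibly a point, with an angle
$\pi/3$ at an endpoint of the steep side and an opposite side of length at most
$w$. Its diameter is at most $2w/\sqrt3$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:finite}}

We work in the equilateral model.

\subsubsection*{Untwisting}
Let $\om$ be generic. Call a direction \emph{thin} if it has a cylinder with
$h(C)>Bw(C)$. We claim that cylinders in different thin directions are
disjoint. Let $C_1,C_2$ be cylinders with $h>Bw$ in two different directions,
and suppose that some cylinders in these directions meet. The class (C1) of the
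first direction is then nonzero on some core curve of the second. All these
core curves are proportional on $L$, so the class is nonzero on the core of
$C_2$. Thus a cylinder parallel to $C_1$ crosses $C_2$, and (C2) gives
$Bw(C_1)\ge h(C_2)>Bw(C_2)$. By symmetry also $w(C_2)>w(C_1)$, a contradiction.

In each thin direction, shear all the cylinders so that the direction of the
steep side becomes perpendicular to them. The steep side makes an angle of at
least $\pi/3$ with the cylinders, so the shear parameter is at most $1/\sqrt3$
in absolute value. We obtain a piecewise affine homeomorphism
$F:(X,\om)\to(X',\om')$. It is $2$-bi-Lipschitz and it turns tangent vectors by
less than $\pi/4$. By (C1), $\om'\in\M$, and $F$ carries $L$ to a branch at
$\om'$.

Let $e=pq$ be a Delaunay edge of $\om$, and let $m$ be the center of $D(e)$.
Then $F(e)$ is homotopic to $\beta=F([p,m]\cup[m,q])$. By convexity, the point
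of $[p,m]$ at distance $s$ from $p$ is at distance at least $s/2$ from
$\partial D(e)$, and likewise for $q$. Parametrize each half of $\beta$ by arc
length $s$ from its singular end. Then
\begin{equation}\label{eq:john}
\dist(\beta(s),\Sigma)\ge s/8,\qquad\text{and $\dot\beta(s)$ stays within
$\pi/4$ of a fixed direction.}
\end{equation}

\subsubsection*{A chart at the boundary}
Suppose that for some $\tau$ there are infinitely many distinct cells
$L_n\cap C_\tau$. Choose a generic $\om_n$ in each, and construct $F_n$ and
$\om'_n$. Label the zeros. After passing to a subsequence, the pointed curves
$(X'_n,\Sigma)$ converge in the Deligne--Mumford compactification. Take a small
polydisk in plumbing coordinates about the limit. Each node gives an annulus
$\{uv=t,\ |u|,|v|\le1\}$ without marked points. We may assume that for each
node $\arg t$ stays in a fixed proper open arc of the circle.

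These conditions define a contractible sector of the polydisk, over which we
trivialize $H^1(X,\Sigma;\Z)$. A pointed curve determines its one-form up to a
scalar, and $\M$ is algebraic. So the points of the sector that correspond to
surfaces on a single branch of $\M$ form a relatively compact semianalytic set.
Such a set has finitely many components. The branch is constant on each
component, and these points are dense in every branch. Hence only finitely many
branches occur over the sector.

The space $L_n$ is obtained by evaluating one of these branches on the integral
classes $F_n(e)$. To reach a contradiction it is thus enough to show that, for
each edge $e$ of $\tau$, \emph{the class of the path $\beta$ is bounded
independently of $n$}. From now on we omit $n$. Implied constants do not depend
on it.

\subsubsection*{The flat metric}
By the geometric compactification theorem~\cite[\S4]{EKZ}, we can pass to a
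further subsequence with the following property. For each component $Y$ of the
limit curve there are scales $M_Y>0$ such that $\om'/M_Y$ converges to a
nonzero form on $Y$, locally uniformly away from the nodes. On a plumbing
annulus $\om'$ has no zeros, so
\begin{equation}\label{eq:annulus}
\om'=c\,u^ke^{\phi(u)}\,\frac{du}u ,
\end{equation}
where $\phi$ is holomorphic and $k\in\Z$ is eventually independent of $n$. The
function $u\phi'(u)$ is bounded on the circles $|u|=1/2$ and $|v|=1/2$, and it
has no constant Laurent term. After adjusting $c$, Cauchy's estimates give
$\phi=O(|u|+|v|)$ for $|u|,|v|\le1/4$. Fix a small $\delta$ such that
$|\phi|\le1/10$ on each \emph{neck} $\{|u|,|v|\le2\delta\}$. We now write $Y$
also for the corresponding component of the complement of the sets
$\{|u|,|v|<\delta\}$ in $X'$. Its diameter is $O(M_Y)$.

We claim that $\dist(\cdot,\Sigma)=O(M_Y)$ on $Y$. This is clear if $Y$ meets
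$\Sigma$. If it does not, consider the exponents $k$ at its ends, with $u$ the
coordinate on $Y$. They add up to $-\chi(Y)>0$, so one of them is positive.
That neck has diameter $O(M_Y)$, and it leads to a component $Y'$ with
$M_{Y'}\asymp|t|^kM_Y=o(M_Y)$. Repeating this, we reach $\Sigma$ after
boundedly many steps.

With \eqref{eq:john}, the claim shows that
\begin{equation}\label{eq:thick}
\beta(s)\in Y\quad\Longrightarrow\quad s=O(M_Y).
\end{equation}
Call a maximal subarc of $\beta$ inside a neck an \emph{excursion} if it
reaches $\{|u|,|v|<\delta\}$. Each excursion uses a length at least comparable
to $M_Y$ in some $Y$. So the number of excursions is bounded.

A fixed basis of $H^1(X,\Sigma;\R)$ is represented over the sector by closed
one-forms that vanish near $\Sigma$, are fixed multiples of $d\arg u$ on the
necks, and are uniformly bounded elsewhere. Here we use that $\arg t$ is
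bounded. On $Y$ these forms are $O(|\om'|/M_Y)$. By \eqref{eq:thick}, their
integrals over the part of $\beta$ outside the excursions are bounded. It
remains to bound the change of $\theta=\arg u$ along one excursion.

\subsubsection*{Necks with $k\ne0$}
By \eqref{eq:john} and \eqref{eq:annulus}, on each half of $\beta$ the argument
of $\frac d{ds}\log u$ is within $\pi/4+1/10<\pi/2$ of $\theta_0-k\theta$, for
a constant $\theta_0$. So $\theta$ increases near every value where
$\theta_0-k\theta\equiv\pi/2$, and decreases near every value where
$\theta_0-k\theta\equiv-\pi/2\pmod{2\pi}$. It cannot cross the first values
downward or the second values upward. Its change is therefore at most $2\pi$ on
each half.

\subsubsection*{Necks with $k=0$}
Let $W$ be the period of $\om'$ around the neck. Then $|W|\asymp|c|\asymp M_Y$
at both ends. Integrating the Laurent series of \eqref{eq:annulus} gives a
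primitive $\frac W{2\pi i}\log u+O(|W|)$. So the change of $\theta$ along an
excursion with holonomy $\zeta$ is $2\pi\Real(\zeta/W)+O(1)$.

If the excursion lies in one half of $\beta$, then $\zeta=O(|W|)$ by
\eqref{eq:thick}. Otherwise it contains $F(m)$, and \eqref{eq:thick} gives
$\zeta=\int_{F(e)}\om'+O(|W|)$. Put $D=D(e)$. If $R_D\le8(B+1)|W|$, then again
$\zeta=O(|W|)$.

Suppose that $R_D>8(B+1)|W|$. The circle $|u|=\text{const}$ through $F(m)$ has
length at most $2|W|$. Its preimage under $F$ is an essential loop at $m$ of
length at most $4|W|$, and it lifts to the inscribed disk of $D$. So it is
homotopic to a closed geodesic through $m$, which lies in a cylinder $C$ with
$w(C)\le4|W|$. By Lemma~\ref{lemma:large}, $h(C)>Bw(C)$. Thus $C$ is one of the
sheared cylinders, and $W$ is parallel to it.

The singular points $p$ and $q$ lie outside the strip of
Lemma~\ref{lemma:large}. So $e$ is homotopic in $D$ to a path made of pieces of
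total length $O(|W|)$ and at most one segment of the steep side crossing $C$.
The map $F$ makes that segment perpendicular to $W$. Hence
$\Real(\zeta/W)=O(1)$ in this case too, and Theorem~\ref{theorem:finite}
follows.\qed

\begin{lemma}\label{lemma:area}
There is a constant $a_0>1$ such that $A(\om)\le a_0$ for every generic
$\om\in\M$ that has $d$ independent saddle connections of length at most $3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:triang}, $\om$ has $d$ independent Delaunay edges of
bounded length. Their periods are linear coordinates on its cell. There are
finitely many choices of the cell and of these edges, so all edges of $\om$
have bounded length.
\end{proof}

\section{The horocycle flow and the gap density}\label{sec:density}

\subsection{Empty triangles and gaps}

Let $h_s=\left[\begin{smallmatrix}1&0\\-s&1\end{smallmatrix}\right]$ and
$a_R=\operatorname{diag}(R^{-1},R)$. Let $\La^*_\om$ consist of the shortest
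vector of $\La_\om$ on each ray from the origin. Put
$$
T_t=\{0<x\le1,\ 0<y<tx\},\qquad n_t(\om)=|\La^*_\om\cap T_t|,\qquad
E(t)=\mu(n_t=0).
$$
By $\SL(2,\R)$-invariance, $E(t)$ is the probability that $\La_\om$ misses any
given triangle of area $t/2$ with a vertex at the origin. In particular
$E(t)=\mu(\rho^2>t)$, which tends to $0$ as $t\to\infty$. By the Siegel--Veech
formula~\cite{Veech98,EMa}, $\int n_t\,d\mu=\lambda t$ with
$0<\lambda<\infty$.

The flow $h_s$ translates the set of slopes of $\La_\om\cap\{0<x\le1\}$. So
under $\mu$ this set is a stationary point process of intensity $\lambda$. It
is almost surely nonempty, and hence unbounded in both directions. Its
\emph{gap law} assigns to a Borel set $J$ the expected number of consecutive
slopes $s<s'$ with $s\in[0,1]$ and $s'-s\in J$, divided by $\lambda$.

\begin{lemma}\label{lemma:cont}
The gap law has a density $f$ that is continuous on $(0,\infty)$, and
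\begin{equation}\label{eq:palm}
E(t)=\lambda\int_t^\infty(u-t)f(u)\,du .
\end{equation}
\end{lemma}

\begin{proof}
Consider the triples $(\om,v,w)$ with $v,w\in\La^*_\om$ and
$\Delta=\det(v,w)>0$, equipped with $\mu$ times counting measure. The group
$\SL(2,\R)$ acts freely and preserves this measure, and the conditions
$v=(1,0)$, $w=(0,\Delta)$ define a cross-section. So the measure is the product
of Haar measure and a $\sigma$-finite measure on the cross-section.

Suppose that $v$ and $w$ have positive first coordinates $a$ and $b$; these are
analogues of the coordinates of~\cite{ACheung,ACL}. Let $s$ be the slope of
$v$, so that $w$ has slope $s+\Delta/(ab)$. Haar measure is
$\Delta^{-1}da\,db\,ds$. Our measure thus takes the form $da\,db\,ds\,d\sigma$,
for a measure $\sigma$ on the cross-section. The two vectors give consecutive
slopes exactly when $(a,b)$ belongs to
$$
P=\{(a,b)\in(0,1]^2:\ \alpha a+\alpha'b>1\text{ whenever }
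\alpha v+\alpha'w\in\La_\om\text{ and }\alpha,\alpha'>0\}.
$$
This set depends only on the orbit of the triple. Substituting $b=\Delta/(ta)$,
we find that the gap law has a density $f$ given by
\begin{equation}\label{eq:mixture}
\lambda f(t)=\int\Bigl(\frac\Delta{t^2}\int_0^1
\mathbf 1_P\Bigl(a,\frac\Delta{ta}\Bigr)\frac{da}a\Bigr)d\sigma .
\end{equation}
Since $\La_\om$ is discrete, $P$ is locally a polygon in the open quadrant. A
hyperbola $ab=\text{const}$ meets $\partial P$ in a finite set, so the
expression in parentheses is continuous in $t$.

Let $l$ be the length of $\{a:(a,1)\in P\}$. If $(a,\Delta/(ta))\in P$, then
$(a,1)\in P$ and $a\ge\Delta/t$. So the expression in parentheses is at most
$l/t$. To see that $l$ is integrable, fix $w$ with $0<b\le1$ and slope in
$[0,1]$. At most one $v$ satisfies $(a/b,1)\in P$, namely the predecessor of
$w$ in the strip $0<x\le b$. Taking expectations gives
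$\int\!\int_0^1bl\,db\,d\sigma\le\lambda$. Dominated convergence in
\eqref{eq:mixture} now shows that $f$ is continuous.

Finally, in a gap of length $u$, the points $s$ for which $(s,s+t)$ contains no
slope fill a length $(u-t)_+$. By stationarity this gives \eqref{eq:palm}.
\end{proof}

\subsection{The analytic pieces}

\begin{lemma}\label{lemma:pieces}
There is a finite set $S\subset\kk$ such that $E$ and $f$ belong to $\F_S(I)$
on each component $I$ of $(0,\infty)\setminus S$.
\end{lemma}

\begin{proof}
Let $V(a)=\nu(\rho>1,\ A\le a)$, which is at most $a^d$. By \eqref{eq:cone},
\begin{equation}\label{eq:EV}
V'(a)=d\cdot a^{d-1}E(1/a).
\end{equation}
By \eqref{eq:rho}, \eqref{eq:cells} and Theorem~\ref{theorem:finite}, $V(a)$ is
a finite positive combination of the volumes of the sets
$$
\{z\in L\cap C_\tau:\ x(e)>1\text{ for all $e$ of type }1\}\cap\{A\le a\}.
$$
Here the first set is a convex polyhedron and $A$ is a quadratic form, both
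defined over $\kk$. So Lemma~\ref{lemma:quadric} applies to each term. By
induction on their construction, the spaces $\F_S(I)$ are closed under
differentiation, and the substitution $a=1/t$ carries them into the
corresponding spaces for $\{0\}\cup\{1/s:0\ne s\in S\}$. The lemma follows from
\eqref{eq:EV} and $E''=\lambda f$.
\end{proof}

\subsection{Small gaps}

\begin{lemma}\label{lemma:poly}
On $(0,1/a_0)$ the function $E$ is a polynomial of degree at most $d-1$.
\end{lemma}

\begin{proof}
Let $m_j(\om)$ be the number of ordered $j$-tuples of distinct Delaunay edges
$e_1,\dots,e_j$ of type $1$ with $x(e_i)\le1$. The number of Delaunay edges is
bounded, and inclusion--exclusion gives
$\mathbf 1_{\rho>1}=1+\sum_{j\ge1}(-1)^jm_j/j!$. By \eqref{eq:EV} it suffices
to show that $W_j(a)=\int_{A\le a}m_j\,d\nu$ is a polynomial of degree at most
$d$ for $a\ge a_0$. We do this by fixing $x$ and integrating over $y$.

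\emph{Coordinates.} We use a variant of Veech's zippered
rectangles~\cite{Veech82}. Cut a generic surface along $e_1,\dots,e_j$, and
along every upward and downward vertical separatrix until it first meets one of
the $e_i$. The pieces are trapezoids with vertical sides, one of which may be a
point. Let $\pi$ be the combinatorial type of this decomposition. It gives a
marking of relative homology.

An \emph{upper class} $\gamma$ is the class of a path that follows some $e_i$
from its tail to an interior point, and then runs vertically upward to a
singular point. It may cross the edges $e_i$ any number of times on the way.
\emph{Lower classes} are defined in the same way, going downward. In both cases
$0<x(\gamma)<x(e_i)$, and the vertical part has length
\begin{equation}\label{eq:zip}
\pm\bigl(y(\gamma)-x(\gamma)\,y(e_i)/x(e_i)\bigr).
\end{equation}
The data $\xi=(\pi,L,x)$ determine the widths of the trapezoids, the vertical
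measured foliation, and the upper and lower classes. Any $y\in L_\R$ for which
the lengths \eqref{eq:zip} are positive determines a surface with the same
data.

The interior of $D(e_i)$ is a union of vertical segments through $e_i$. So the
frames $D(e_i)$ are empty exactly when $y(\gamma)\ge x(\gamma)$ for all upper
classes and $y(\gamma)\le0$ for all lower classes. Let $K_\xi\subset L_\R$ be
the closed convex set defined by these inequalities and by
$0\le y(e_i)\le x(e_i)$. Where the last inequalities are strict, the others
force the lengths \eqref{eq:zip} to be positive. Thus, up to a null set,
$K_\xi$ is the set of all surfaces, with a tuple of the kind being counted,
that have data $\xi$. On a branch, $\nu$ is a multiple of $dx\,dy$. Fubini's
theorem therefore gives a measure $d\xi$ on the set of data such that
\begin{equation}\label{eq:fubini}
W_j(a)=\int\vol\bigl(K_\xi\cap\{A\le a\}\bigr)\,d\xi .
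\end{equation}
We may discard the $\xi$ for which $K_\xi$ has empty interior. For almost all
the others, almost every point of $K_\xi$ is generic, and the vertical
foliation is uniquely ergodic by~\cite{KMS}. Fix such a $\xi$. Then $A$ is a
linear function of $y$.

\emph{The fiber is a polyhedron.} The widths of the trapezoids are fixed and
the slopes of the $e_i$ are bounded. Hence $|y|\le C_\xi A(y)$ on
$K_\xi\cap\{A\ge1\}$. Let $|\gamma|$ be the length \eqref{eq:zip} at a
reference point $y_0\in\inte K_\xi$. Only finitely many classes have
$|\gamma|$ below a given bound. By unique ergodicity, as $|\gamma|\to\infty$
the linear forms $y\mapsto y(\gamma)/|\gamma|$ converge to $A/A(y_0)$ along
upper classes and to $-A/A(y_0)$ along lower classes. So all but finitely many
of the inequalities are strict on the whole region $A\ge1$, $|y|\le2C_\xi A$.
It follows that $K_\xi\cap\{A\ge1\}$ is a polyhedron, on which $A$ is proper.

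\emph{Its vertices have bounded area.} At a vertex with $A>1$, equality holds
for $d$ independent classes, each of which is an $e_i$, an upper class or a
lower class. At nearby generic points of $K_\xi$, \eqref{eq:zip} shows that
these classes are represented by paths of length at most $\sqrt2+1+o(1)<3$.
Pulling the paths tight gives $d$ independent saddle connections of length at
most $3$. By Lemma~\ref{lemma:area}, $A\le a_0$ at the vertex.

Consequently, for $a>a_0$ the polytopes $K_\xi\cap\{A=a\}$ have a fixed
combinatorial type, and their vertices are affine in $a$. So for $a\ge a_0$ the
integrand in \eqref{eq:fubini} is a polynomial in $a$ of degree at most $d$.
The constant $a_0$ does not depend on $\xi$, and $W_j$ is finite. Lagrange
interpolation gives the same conclusion for $W_j$.
\end{proof}

Thus $f$ is a polynomial of degree at most $d-3$ near $0$, and we define $f(0)$
by continuity.

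\begin{lemma}\label{lemma:positive}
If $d\ge3$ then $f(0)>0$.
\end{lemma}

\begin{proof}
We first find a surface in $\M$ with two independent horizontal saddle
connections. Start from a horizontally periodic surface, sheared so that it has
no vertical saddle connection. If it has no such pair, the classes in $L_\R$
that vanish on the horizontal saddle connections form a space of dimension
$d-1\ge2$. This space consists of combinations of the $\gamma_C^*$, and it
contains $y=\sum h(C)\gamma_C^*$. Choose in it $\eta=\sum b_C\gamma_C^*$, not
proportional to $y$, with some $b_C>0$. Replace $y$ by $y-s\eta$, and increase
$s$ until one of the heights $h(C)-sb_C$ vanishes.

Some cylinder survives. Cut along its central curve, and along the vertical
separatrices until they meet that curve. This gives rectangles of constant
widths, and the lengths of the separatrices have positive limits. So the
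deformation has a limit in the stratum, and hence in $\M$. A saddle connection
crossing a collapsed cylinder tends to a chain of horizontal saddle
connections, and $\eta$ is nonzero on this chain. On the other hand, $\eta$
vanishes on the boundary of a surviving cylinder. So the limit surface has two
independent horizontal saddle connections $\gamma_1,\gamma_2$.

Normalize the area, and apply some $a_R$ to make both shorter than $1/2$. For
small $t$, the nearby surfaces with $0<y(\gamma_i)<t\,x(\gamma_i)$ for $i=1,2$
have measure at least $ct^2$, where $c>0$. Almost all of them have $n_t\ge2$.
Hence
$$
E(t)-1+\lambda t=\int(n_t-1)_+\,d\mu\ge ct^2 .
$$
By \eqref{eq:palm}, the left side is $\lambda f(0)t^2/2+o(t^2)$.
\end{proof}

\subsection{Large gaps}

\begin{lemma}\label{lemma:tail}
For large $t$, $E(t)\asymp t^{-r}$.
\end{lemma}

\begin{proof}
\emph{Lower bound.} Take the surface of (C3), with area one. Triangulate it by
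its horizontal saddle connections and by saddle connections that cross one
cylinder. In a small fixed neighborhood, consider the surfaces on which the
formerly horizontal edges have slopes in $[-\eps,\eps]$. They have measure at
least $c\eps^r$, where $c>0$.

On such a surface each former cylinder develops onto the region between the
graphs of two $\eps$-Lipschitz functions, which differ by at least a constant
$h_0>0$. A saddle connection with holonomy $(x,y)$, where $y>\eps x>0$, starts
on a lower graph and cannot return to it. So it reaches the upper graph, and
$y\ge h_0-\eps x>h_0-y$. Thus $\La_\om$ misses the triangle
$\{\eps x<y<2\eps x,\ x\le h_0/(4\eps)\}$. This gives
$E(h_0^2/(16\eps))\ge c\eps^r$.

\emph{Upper bound.} Let $\om\in\M_1$ be generic with $\rho^2>t$, and pass to
the equilateral model. Every sector of type $1$ at a singular point contains an
empty frame $D$ with that vertex and with $R_D\asymp\sqrt t$. As
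$\La_\om=-\La_\om$, the opposite sectors contain empty triangles of the same
size. A disk of radius $1$ cannot embed in $X$, so the center of each triangle
lies on a closed geodesic of length at most $2$. By Lemma~\ref{lemma:large},
the cylinder of this geodesic has height at least $R_D-2$, and therefore
circumference $O(t^{-1/2})$. For large $t$, distinct cylinders obtained in this
way are disjoint, since all their heights exceed all their circumferences. By
the same lemma, every ray in one of the sectors enters one of these cylinders
within distance $O(t^{-1/2})$.

Choose a direction of type $1$ that has no saddle connection, so that its flow
is minimal. Let $\Gamma$ be the union of $\Sigma$, the boundaries of our
cylinders, and the forward and backward separatrices in this direction, each
stopped when it enters one of the cylinders. The length of $\Gamma$ is
$O(t^{-1/2})$. A component of $X\setminus\Gamma$ other than a cylinder is swept
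out by an interval of regular trajectories going from one cylinder to the next.
So it is a disk.

Each component of $\Gamma$ meets $\Sigma$. Hence $H_1(\Gamma,\Sigma)$ is
generated by paths of length $O(t^{-1/2})$ between singular points, and these
can be pulled tight in $X$. Let $\eta\in L_\R$ vanish on all the resulting
saddle connections. Then $\eta$ comes from
$H^1(X,\Gamma)\cong H_1(X\setminus\Gamma)$, so it is a combination of the
classes $\gamma_C^*$ of disjoint cylinders. Such classes have isotropic image
in $H^1(X;\R)$. So the space of these $\eta$ has dimension at most
$r+(d-2r)=d-r$. We conclude that $\om$ has $r$ independent saddle connections
of length $O(t^{-1/2})$. By (C4), $E(t)=O(t^{-r})$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

\subsection{From horocycle arcs to gaps}

For $\om\in\M_1$, let $\mu_R^\om$ be the distribution of $a_Rh_s\om$ with $s$
uniform in $[0,1]$.

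\begin{Theorem}\label{theorem:general}
Suppose that $\mu^\om_R\to\mu$ along a sequence $R\to\infty$. Then, along this
sequence, $N(R)/R^2\to\lambda$ and $|\G_R\cap(a,b)|/N(R)\to\int_a^bf$ for all
$0\le a<b\le\infty$.
\end{Theorem}

\begin{proof}
Fix $t>0$. The restriction of $n_t$ to $\M_1$ is constant near any generic
surface that has no holonomy vector on $\partial T_t$. Indeed, the saddle
connections of this surface persist nearby, and every saddle connection of
bounded length on a nearby surface comes from a chain of parallel ones. By
genericity these remain parallel in $\M$, so no new slope appears. Thus $n_t$
is continuous $\mu$-almost everywhere.

Let $\ell$ denote the length of the shortest saddle connection. By
\cite[Theorems 5.1 and 5.2]{EMa}, the number of holonomy vectors in a fixed
bounded set is $O(\ell^{-5/4})$, and
$\sup_{R\ge1}\int\ell^{-3/2}d\mu_R^\om<\infty$. The second bound is stated
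there for circles. It applies to our arcs because $h_s=br_\theta$, with
$r_\theta$ a rotation and $b$ upper triangular, and $a_Rba_R^{-1}$ is bounded.
So $n_t$ is uniformly integrable, and
$$
\int n_t\,d\mu^\om_R\to\lambda t,\qquad\mu_R^\om(n_t=0)\to E(t).
$$

Now $n_t(a_Rh_s\om)$ is the number of slopes of $\La_\om\cap\{0<x\le R\}$ in
$(s,s+t/R^2)$. The counting bound, applied to $a_R\om$ and $a_Rh_1\om$, shows
that only $O(R^{5/4})$ of these slopes are within $t/R^2$ of $0$ or $1$. The
first limit therefore says that $N(R)/R^2\to\lambda$. Since saddle connection
directions are dense, the second says that
$$
R^{-2}\sum_{u\in\G_R}(u-t)_+\to E(t).
$$
The left sides are convex in $t$ and $E$ is differentiable, so their one-sided
derivatives converge to $E'(t)$. By \eqref{eq:palm}, both
$R^{-2}|\G_R\cap(t,\infty)|$ and $R^{-2}|\G_R\cap[t,\infty)|$ tend to
$\lambda\int_t^\infty f$. The theorem follows.
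\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}

Let $\om$ have orbit closure $\M$. By \cite{EMM} and
\cite[Theorem 1.1]{Forni}, $\mu_R^\om\to\mu$ as $\log R\to\infty$ outside a set
of density zero. Theorem~\ref{theorem:general} gives \eqref{eq:limit}.

For the almost everywhere statement, let $\psi\in C_c(\M_1)$ be a smooth vector
for $\SL(2,\R)$. The spectral gap of Avila--Gou\"ezel~\cite{AG} implies that
the covariance of $\psi$ and $\psi\circ h_s$ is $O((1+|s|)^{-\kappa})$ for some
$\kappa\in(0,1)$. As $a_Rh_s=h_{R^2s}a_R$, the function
$\om\mapsto\mu_R^\om(\psi)$ has variance $O(R^{-2\kappa})$. By the
Borel--Cantelli lemma it tends to $\mu(\psi)$ almost surely along the sequence
$R=e^{n/m}$, for each fixed $m$. Uniform continuity of $\psi$ along the
diagonal flow gives convergence along all $R$. Taking a countable dense set of
$\psi$, we get $\mu_R^\om\to\mu$ for almost every $\om$.

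Properties (i) and (ii) follow from
Lemmas~\ref{lemma:cont}--\ref{lemma:positive}. For (iii), let $I$ be the
unbounded component of $(0,\infty)\setminus S$. For large $t$, each element of
$\F_S(I)$ is a finite sum of terms $t^{j/2}(\ln t)^kH(1/t)$, with $j\in\Z$,
$k\ge0$, and $H$ analytic at $0$. This holds because the operations defining
$\F_S(I)$ preserve such sums. By Lemma~\ref{lemma:tail}, the leading term of
$E$ is $ct^{-r}$ with $c>0$. The expansion can be differentiated term by term,
so $t^{r+2}f(t)\to cr(r+1)/\lambda$.\qed

\section{Further questions}

\subsection{The exceptional set}\label{subsec:Z}

\begin{ques}
Does \eqref{eq:limit} hold with $Z=\emptyset$ for every translation surface?
\end{ques}

\noindent
By Theorem~\ref{theorem:general}, it would suffice to know that expanding
horocycle arcs equidistribute with no exceptional times. This conjecture is
discussed in~\cite{Forni}. A resolution of Forni's conjecture on
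horocycle-invariant measures, relying on work in preparation, is announced
in~\cite{Ann}; see also the announcement by Solan reported in~\cite{FS}. We
have not used these announcements.

\subsection{The number of pieces}

Our proof places the break points of $f$ among the reciprocals of critical
values of the area on finitely many affine spaces. It shows that at least one
break point occurs, but it does not decide which candidates do.

\begin{ques}
How does the number of break points of the principal stratum grow with the
genus?
\end{ques}

\appendix

\section{Volume computations}\label{appendix:volume}

The following lemma rests on the classical reduction of the volume of a
polytope to the volumes of its facets by the divergence theorem. The faces of
an unbounded polyhedron may contribute infinite volumes, so we truncate first.

\begin{lemma}\label{lemma:quadric}
Let $P\subset\R^n$ be a convex polyhedron and $q$ a polynomial of degree at
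most two, both defined over a field $\kk\subset\R$. Suppose that
$V(a)=\vol(P\cap\{q\le a\})$ is finite for all $a$. Then there is a finite set
$S\subset\kk$ such that $V|_I\in\F_S(I)$ for each component $I$ of
$\R\setminus S$.
\end{lemma}

\begin{proof}
Let $P_T=\overline P\cap[-T,T]^n$. For large $T$ its combinatorial type is
constant, and the affine hull of each face is a translate of a fixed subspace
by a vector that is affine in $T$. All these data are defined over $\kk$. For a
face $Q$ of dimension $m$, let $V_Q(a)$ be the $m$-dimensional volume of
$Q\cap\{q\le a\}$. It is $O(T^m)$. Below, $Q'$ runs over the facets of $Q$.
There are two cases.

In the first case, $q$ has a critical point $z_Q$ on the affine hull of $Q$ for
every $T$. We can choose $z_Q$ affine in $T$ over $\kk$, and then
$c_Q=q(z_Q)\in\kk[T]$. The derivative of $q$ along the vector field $z-z_Q$ is
$2(q-c_Q)$. The divergence theorem gives, in the sense of distributions in $a$,
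\begin{equation}\label{eq:ode1}
mV_Q-2(a-c_Q)V_Q'=\sum_{Q'}b_{Q'}V_{Q'},
\end{equation}
where $b_{Q'}=O(T)$ is the signed distance from $z_Q$ to the affine hull of
$Q'$. This equation has the integrating factor $|a-c_Q|^{-m/2-1}$.

In the second case, there is a constant vector field tangent to $Q$, in the
kernel of the Hessian of $q|_Q$, along which the derivative of $q$ is a nonzero
affine function of $T$ alone. The divergence theorem now gives, for large $T$,
\begin{equation}\label{eq:ode2}
V_Q'=\sum_{Q'}b_{Q'}V_{Q'},\qquad b_{Q'}=O(1).
\end{equation}

Let $S$ consist of $0$ and of those $c_Q$ that do not depend on $T$. The other
$c_Q$ tend to $\pm\infty$ with $T$. Fix $I$ and a compact interval
$J\subset I$. Call a family $(G_T)$ of functions on $J$ \emph{tame} if it
satisfies two conditions. First, $\sup_J|G_T|$ grows at most polynomially in
$T$. Second, for every $N$ there is a finite-dimensional subspace of $\F_S(I)$,
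independent of $T$, whose uniform distance on $J$ from $G_T$ is $O(T^{-N})$.

Tame families are closed under sums, under multiplication by polynomially
bounded scalars, and under integration from a point of $J$. They are also
closed under multiplication by $|a-c_Q|^{j/2}$, $j\in\Z$. If $c_Q$ is constant,
this follows from the definition of $\F_S(I)$. Otherwise we replace
$(1-a/c_Q)^{j/2}$ by a Taylor polynomial of high order, and use that $\F_S(I)$
is closed under multiplication by $a$.

For a vertex $Q$, $V_Q$ is constant on $J$ when $T$ is large. Solving
\eqref{eq:ode1} and \eqref{eq:ode2}, we see by induction on $m$ that every
$V_Q$ is tame. In particular $V_{P_T}$ is tame, and it converges to $V$
uniformly on $J$. Finite-dimensional subspaces are closed, so $V$ agrees on $J$
with an element of $\F_S(I)$. By analyticity this element does not change when
$J$ is enlarged.
\end{proof}

\end{document}
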